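\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\rad}[1]{\langle #1\rangle}

\title{Polylogarithmic and Gaussian fluctuations\\ for oil and water aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the fluctuations of the oil and water model started from $n$ particles of each type at the origin of $\Z^d$. For $d\geq 2$, we prove that the set of sites that fire differs from a Euclidean ball, of radius of order $n^{1/(d+2)}$, only in a shell of polylogarithmic width. For $d=1$, we prove a central limit theorem for the odometer at scale $n^{7/6}$ and compute the asymptotics of its variance. This confirms a prediction of Candellero, Ganguly, Hoffman, and Levine. Finally, we show that the distances of the rightmost and leftmost particles from the origin have jointly Gaussian fluctuations of order $n^{1/6}$, with correlation $1/4$.
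\end{abstract}

\textbf{2020 Mathematics Subject Classification.} 60K35, 60F05, 60G50, 82C24.\\
\textbf{Keywords.} oil and water, abelian network, limit shape, fluctuations, odometer function, least action principle.

\section{Introduction}

Bond and Levine \cite{BL16} proposed the oil and water model as an example of an abelian network with more than one type of particle. It is a two-type relative of internal diffusion-limited aggregation (IDLA) \cite{DF91}, in which a particle can move only in the presence of a particle of the other type.

Place $n$ oil particles and $n$ water particles at the origin $o$ of $\Z^d$. A site holding at least one particle of each type may \emph{fire}: it sends one oil and one water particle to two independent, uniformly chosen neighbors. The process stops when no site holds both types. The number $u_n(x)$ of firings at $x$ does not depend on the order of the firings, and $u_n$ is called the \emph{odometer}. We write $\mathcal S_n=\{u_n>0\}$ for the set of sites that fire.

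For IDLA, the shape theorem of \cite{LBG92} was followed by a theory of fluctuations. In dimensions $d\geq2$ the boundary of the cluster deviates from a sphere by at most logarithmic amounts \cite{AG13,JLS12,JLS13}, and averaged deviations are Gaussian \cite{JLS14}. For oil and water, the closest earlier work is that of Candellero, Ganguly, Hoffman, and Levine \cite{CGHL17}. They proved for $d=1$ that the odometer has order $n^{4/3}$, and that all but a vanishing fraction of the particles stop within distance $n^{1/3+\varepsilon}$. They also showed that if the rescaled odometer converges, then its limit is $\frac1{72\pi}((18\pi)^{1/3}-|x|)_+^4$. Among their open problems, they predict that the standard deviation of the odometer has order $n^{7/6}$, ask for the position of the rightmost particle, and conjecture a spherical shape of radius $n^{1/(d+2)}$ in higher dimensions. Candellero, Stauffer, and Taggi \cite{CST21} later proved fixation at every density on vertex-transitive graphs.

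This paper concerns the fluctuations of the model. The first-order asymptotics are contained in our estimates and are not assumed. Set
\[
\kappa=\sqrt{\frac{2d-1}{2d\pi}},
\]
and let $\varphi\in C^2(0,\infty)$ be the function that is positive on $(0,1)$, vanishes on $[1,\infty)$, and solves
\begin{equation}\label{eq:ode}
\varphi''(s)+\frac{d-1}{s}\varphi'(s)=2d\kappa\sqrt{\varphi(s)}.
\end{equation}
Its existence and uniqueness are proved in Lemma~\ref{lem:ode}. Define
\[
\mathfrak m=\kappa\int_{\mathbb R^d}\sqrt{\varphi(|y|)}\,dy,\qquad R=R_n=(n/\mathfrak m)^{1/(d+2)},\qquad \B_r=\{x\in\Z^d:|x|\leq r\}.
\]

\begin{theorem}\label{thm:main}
Let $d\geq2$. There is $c>0$ such that for every $\varepsilon>0$ and all $n\geq N(\varepsilon)$, the following hold with probability at least $1-e^{-c(\log n)^2}$.
\begin{enumerate}[label=(\alph*)]
\setlength\itemsep{0em}
\item (Shape fluctuations) $\B_{R-(\log n)^{20}}\subseteq\mathcal S_n\subseteq\B_{R+(\log n)^{20}}$.
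\item (Odometer fluctuations) $\big|u_n(x)^{1/4}-R\,\varphi(|x|/R)^{1/4}\big|\leq(\log n)^{20}$ for all $|x|\geq\varepsilon R$.
\end{enumerate}
\end{theorem}

On the line the fluctuations are much larger, and we identify their law. Here $\varphi(s)=\frac1{72\pi}(1-s)_+^4$ and $R=(18\pi n)^{1/3}$. For $s,t\in(-1,1)$, let
\[
\chi(t)=\begin{cases}(1-t)^3,&t\geq0,\\ \frac15\big(6(1+t)^{-2}-(1+t)^3\big),&t\leq0,\end{cases}
\qquad G(s,t)=\tfrac13\,\chi(s\vee t)\,\chi(-(s\wedge t)).
\]
With $\mathsf B$ a standard Brownian motion, define
\[
\mathcal Z(s)=\frac{\sigma}{\sqrt{72\pi}}\int_{-1}^1G(s,t)(1-|t|)^2\,d\mathsf B_t,\qquad\text{where}\quad \sigma^2=\frac13-\frac{3-\sqrt3}{2\pi}.
\]
Let $r_n^+$ and $-r_n^-$ be the final positions of the rightmost and leftmost particles.

\begin{theorem}\label{thm:main2}
Let $d=1$. The following hold as $n\to\infty$.
\begin{enumerate}[label=(\alph*)]
\setlength\itemsep{0em}
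\item (Odometer) The finite-dimensional distributions of
\[
R^{-7/2}\Big(u_n(\lfloor sR\rfloor)-\tfrac{R^4}{72\pi}(1-|s|)^4\Big),\qquad s\in(-1,1),
\]
converge to those of $\mathcal Z$. Moreover, $R^{-7}\operatorname{Var}u_n(\lfloor sR\rfloor)\to\operatorname{Var}\mathcal Z(s)>0$. In particular,
\[
\operatorname{Var}u_n(o)\sim\frac{\sigma^2}{3564\pi}(18\pi n)^{7/3}.
\]
\item (Extreme particles) The vector $R^{-1/2}(r_n^+-R,\,r_n^--R)$ converges in law to a centered Gaussian vector. Its coordinates have variance $(8\pi+12\sqrt3-36)/33$ and correlation $1/4$.
\end{enumerate}
\end{theorem}

Our starting point is the work of Kaiser, Sava-Huss, and \"Uberbacher \cite{KSU26} on the abelian sandpile on the comb, which builds on \cite{HS12}. There a tooth absorbs an amount of sand proportional to the square root of the odometer at its base. The backbone values therefore solve a discrete form of $f''=\sqrt{8f}$, and they are trapped between the explicit functions $x^4/18+x^2/2$ and $x^4/18+x^3$. Oil and water has the same square-root absorption, because the number of particles left at a site is the modulus of a random walk run for as many steps as its neighbors fire. We adopt the idea of a quartic profile with a cubic correction. Our comparison functions are $U\pm\Lambda U^\alpha$, where $U$ vanishes to fourth order at the boundary and $\alpha$ is slightly smaller than $3/4$.

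The new difficulty is that the absorption is random, is evaluated at the unknown odometer, and fluctuates by as much as its mean. Our comparison functions are therefore not supersolutions or subsolutions site by site. We show that their defect is small after averaging against a Green function, by chaining in the sense of Dudley \cite{D67} over piecewise affine approximations of the odometer. We then argue at a point of contact, as is usual for viscosity solutions; see \cite{PS13} for such arguments in sandpiles. On the line, the resulting bounds are accurate enough to linearize the equation, and the least action principle carries the Gaussian limit from the bulk to the edge.

\textbf{Outline.} Section~\ref{sec:prelim} defines the model and the limit profile. Section~\ref{sec:barriers} constructs the comparison functions, and Section~\ref{sec:noise} contains the probabilistic estimates. We prove Theorem~\ref{thm:main} in Section~\ref{sec:shape} and Theorem~\ref{thm:main2} in Section~\ref{sec:line}. The last section lists open questions.

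\section{Preliminaries}\label{sec:prelim}

\textbf{Conventions.} Throughout, $n$ is large, $\lambda=\log n$, and $u=u_n$. The constants $c,C>0$ depend only on $d$, and $a\asymp b$ means $ca\leq b\leq Ca$. An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-e^{-c\lambda^2}$, uniformly in any further parameters. This property is preserved by intersections of $n^C$ events. We put
\[
\beta=1\quad\text{if }d\geq2,\qquad\beta=\tfrac12\quad\text{if }d=1.
\]
Let $\mathcal E$ be the set of the $2d$ unit vectors of $\Z^d$, and write
\[
\nabla_ef(x)=f(x+e)-f(x),\qquad Pf(x)=\frac1{2d}\sum_{e\in\mathcal E}f(x+e),\qquad L=P-\mathrm{Id}.
\]
Simple random walk is denoted by $(X_j)$. For $Q\subseteq\Z^d$, let $Q^+$ be the set of sites within $\ell^\infty$-distance $1$ of $Q$.

\textbf{The oil and water model.} Let $I_y^j$ and $\hat I_y^j$, for $y\in\Z^d$ and $j\geq1$, be independent and uniform on $\mathcal E$. The $j$-th firing of $y$ sends an oil particle to $y+I_y^j$ and a water particle to $y+\hat I_y^j$. For $v:\Z^d\to\N_0$, set
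\[
A_{y,e}(t)=\sum_{j\leq t}\Big(\mathbf 1\{I_y^j=e\}-\frac1{2d}\Big),\qquad a_x(v)=\sum_{e\in\mathcal E}A_{x-e,e}(v(x-e)),
\]
and define $\hat A$ and $\hat a$ in the same way from $\hat I$. If each $y$ has fired $v(y)$ times, then $x$ holds $n\delta_o(x)+Lv(x)+a_x(v)$ oil particles, and similarly for water. Put
\[
Z_x=a_x-\hat a_x,\qquad F_x=-\min(a_x,\hat a_x)=\tfrac12|Z_x|-\tfrac12(a_x+\hat a_x).
\]
The number of oil-water pairs at $x$ is then
\begin{equation}\label{eq:pairs}
n\delta_o(x)+Lv(x)-F_x(v).
\end{equation}
This quantity is nondecreasing in the values of $v$ at the neighbors of $x$. When the process stops, it vanishes everywhere, so
\begin{equation}\label{eq:main}
Lu=F(u)-n\delta_o.
\end{equation}
The \emph{least action principle} (\cite{BL16}, \cite[Section~2.1]{CGHL17}) states that if $v$ is finitely supported and \eqref{eq:pairs} is nonpositive everywhere, then the process stops and $u\leq v$. In particular, $u_n\leq u_N$ for $n\leq N$.

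\textbf{Estimates for the stacks.} For deterministic $v$, let $\bar F_x(v)=\E F_x(v)$ and $\tilde F=F-\bar F$. These functions of $v$ will also be evaluated at random arguments. The variable $Z_x(v)$ is a sum of $2dPv(x)$ independent copies of a symmetric $\{-1,0,1\}$-valued variable, and its variance is $(2-1/d)Pv(x)$. The Berry--Esseen bound in Wasserstein distance \cite{G10} gives
\begin{equation}\label{eq:mean}
\big|\bar F_x(v)-\kappa\sqrt{Pv(x)}\big|\leq C.
\end{equation}
By Hoeffding's inequality, w.o.p.
\begin{equation}\label{eq:mod}
|A_{y,e}(t)-A_{y,e}(t')|\leq\lambda\sqrt{|t-t'|}\qquad\text{for all }y\in\B_n,\ e\in\mathcal E,\ 0\leq t,t'\leq n^3,
\end{equation}
and the same holds for $\hat A$. On this event, $|F_x(v)-F_x(v')|\leq C\lambda\max_{y\sim x}|v(y)-v'(y)|^{1/2}$ for $x\in\B_{n-1}$ and all $v,v'\leq n^3$. The same bound holds for $\bar F$ by the Cauchy--Schwarz inequality, and hence for $\tilde F$.

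Finally, let $v,v'$ and $q:Q\to\mathbb R$ be deterministic, with $Q$ finite. Then w.o.p.
\begin{equation}\label{eq:subg}
\Big|\sum_{y\in Q}q(y)\big(\tilde F_y(v)-\tilde F_y(v')\big)\Big|\leq C\lambda\,\|q\|_{2,Q}\,\max_{Q^+}|v-v'|^{1/2},
\end{equation}
where $\|\cdot\|_{2,Q}$ is the $\ell^2$-norm on $Q$. Indeed, each difference is centered, and it is sub-Gaussian with variance proxy $C\max_{Q^+}|v-v'|$ by Hoeffding's inequality for $a$ and $\hat a$. The differences in one residue class modulo $3\Z^d$ are independent.

\textbf{Green function.} Let $g$ be the Green function of simple random walk if $d\geq3$, and minus the potential kernel if $d\leq2$. Then $Lg=-\delta_o$ and
\begin{equation}\label{eq:green}
g(x)=\Gamma(|x|)+O(|x|^{-d}),\qquad\Gamma'(s)=-\frac{2}{\omega_d}s^{1-d},
\end{equation}
where $\omega_d$ is the volume of the unit ball and $\Gamma$ has a suitable additive constant \cite[Sections~4.3 and~4.4]{LL10}. For $d=1$ we have $g(x)=-|x|$ and $\Gamma(s)=-s$. Also $\nabla_eg(x)<0$ whenever $x\cdot e\geq0$, since the heat kernel of the continuous-time walk is strictly decreasing in each $|x_i|$.

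We use the following interior estimate. Suppose that $|v|\leq M$ on $x+[-4\ell,4\ell]^d$ and $|Lv|\leq H_0$ on $x+[-3\ell,3\ell]^d$, where $\ell\in\N$. Then the second differences of $v$ inside $x+[-2\ell,2\ell]^d$ satisfy
\begin{equation}\label{eq:second}
|\nabla_e\nabla_{e'}v|\leq C\big(M\ell^{-2}+H_0\log(2\ell)\big).
\end{equation}
To see this, let $v_1=-\sum_y(g(\cdot-y)-g(\ell e_1))Lv(y)$, summed over $y\in x+[-3\ell,3\ell]^d$. By \eqref{eq:green}, on the largest cube $|v_1|\leq CH_0\ell^2$, and the second differences of $v_1$ are at most $CH_0\log(2\ell)$. The difference estimates \cite[Theorem~1.7.1]{L91} apply to the harmonic function $v-v_1$.

\textbf{The limit profile.} We collect the properties of \eqref{eq:ode} that we need.

\begin{lemma}\label{lem:ode}
The function $\varphi$ exists and is unique, and $\mathfrak m<\infty$. On every interval $[s_0,1)$ with $s_0>0$, $\varphi$ is comparable to $(1-s)^4$ and $-\varphi'$ is comparable to $(1-s)^3$. Moreover,
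\begin{equation}\label{eq:energy}
\varphi'^2\geq\tfrac43\cdot2d\kappa\,\varphi^{3/2}.
\end{equation}
\end{lemma}
\begin{proof}
On $(0,1)$ the problem is equivalent to $\varphi=T\varphi$, where
\[
Tf(s)=2d\kappa\int_s^1r^{1-d}\int_r^1t^{d-1}\sqrt{f(t)}\,dt\,dr.
\]
The map $T$ preserves the class of continuous functions on $[s_0,1)$ that are comparable to $(1-s)^4$. It is monotone and homogeneous of degree $1/2$, so it is a contraction for the complete metric $\sup|\log(f_1/f_2)|$ on this class. Its fixed points for different $s_0$ agree. This gives existence, and the bounds on $\varphi$ and $\varphi'$.

For any solution, $\frac12\varphi'^2-\frac{4d}3\kappa\varphi^{3/2}$ has derivative $-(d-1)\varphi'^2/s$ and vanishes at $1$. This proves \eqref{eq:energy}, which implies $\varphi\geq c(1-s)^4$. As $\varphi$ is decreasing, $T\varphi$ is at most a multiple of $(1-s)^2\sqrt\varphi$ on $[s_0,1)$. Thus every solution lies in the class above, and uniqueness follows.

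Let $N(s)=\kappa\int_{|y|>s}\sqrt{\varphi(|y|)}\,dy$. Then $\varphi'=N\Gamma'$, so $\varphi(s)\leq N(s)(\Gamma(s)-\Gamma(1))$. Therefore $-(\sqrt N)'\leq Cs^{d-1}(\Gamma(s)-\Gamma(1))^{1/2}$, which is integrable at $0$. Hence $\mathfrak m=N(0+)<\infty$.
\end{proof}

The function $W(s)=R^4\varphi(s/R)$ also satisfies \eqref{eq:ode} and \eqref{eq:energy}, and $\kappa\int\sqrt{W(|y|)}\,dy=n$. By the lemma and the identity $\varphi'=N\Gamma'$,
\begin{equation}\label{eq:W}
\begin{aligned}
W(s)&\asymp n(\Gamma(s)-\Gamma(R)),&|W'(s)|&\asymp ns^{1-d}&&\text{for }s\leq7R/8,\\
W(s)&\asymp(R-s)^4,&|W'(s)|&\asymp(R-s)^3&&\text{for }R/8\leq s\leq R.
\end{aligned}
\end{equation}

\section{Comparison functions}\label{sec:barriers}

We transfer $W$ to the lattice by means of the radius $\rad x=\Gamma^{-1}(g(x))$. It equals $|x|$ when $d=1$. For $d\geq2$, \eqref{eq:green} gives $\rad x=|x|+O(1/(1+|x|))$ and $\rad x\asymp1+|x|$. Define
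\[
U(x)=W(\rad x),\qquad V=\lfloor U\rfloor,\qquad z(x)=(R-|x|)_+,
\]
and let $\rho(x)=1+\min(|x|,z(x))$ if $d\geq2$, and $\rho(x)=1+z(x)$ if $d=1$.

By \eqref{eq:W}, we have $U\leq CnR$ everywhere, $U=0$ outside $\B_{R+1}$, and $U+1\asymp(1+z)^4$ outside $\B_{R/4}$. Where $z(x)\geq3$, we also have $U\geq cz^4$, the values of $U$ at $x$ and at its neighbors are comparable, and
\begin{equation}\label{eq:logder}
\frac{c}{\lambda\rho(x)}\leq\frac{|W'(\rad x)|}{U(x)}\leq\frac C{\rho(x)}.
\end{equation}

\begin{lemma}\label{lem:U}
On $\Z^d$ we have $\big|LU+n\delta_o-\kappa\sqrt U\big|\leq C\sqrt{U+1}/\rho$. Where $z(x)\geq3$,
\begin{equation}\label{eq:grad}
\frac1{4d}\sum_e(\nabla_eU(x))^2\geq\max\Big(c,\,1-\frac C{\rho(x)}\Big)\frac{W'(\rad x)^2}{2d}.
\end{equation}
\end{lemma}
\begin{proof}
For $d=1$ we have $U=z^4/(72\pi)$, and both claims follow by expanding the fourth power and using $n=R^3/(18\pi)$.

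Let $d\geq2$. Where $z<3$, all terms in the first claim are bounded, so assume $z(x)\geq3$. Write $U=\Phi(g)$, where $\Phi(\Gamma(s))=W(s)$. Then
\[
\Phi'(\Gamma(s))=\kappa\int_{|y|>s}\sqrt{W(|y|)}\,dy,\qquad\Phi''(\Gamma(s))\Gamma'(s)^2=2d\kappa\sqrt{W(s)}.
\]
Differentiating the second identity gives $|\Phi'''(\Gamma(s))|\,|\Gamma'(s)|^3\leq C\sqrt{W(s)}/\min(s,R-s)$. By \eqref{eq:green},
\[
\frac1{4d}\sum_e(\nabla_eg(x))^2=\frac{\Gamma'(\rad x)^2}{2d}\Big(1+O\Big(\frac1{1+|x|}\Big)\Big).
\]
Taylor's formula now yields
\[
LU(x)=-\Phi'(g(o))\delta_o(x)+\kappa\sqrt{U(x)}+O\big(\sqrt{U(x)}/\rho(x)\big).
\]
By \eqref{eq:W}, $n-\Phi'(g(o))=\kappa\int_{|y|<\rad o}\sqrt{W(|y|)}\,dy=O(\sqrt{U(o)})$. This proves the first claim.

Next, $\nabla_eU=W'(\rad x)\nabla_eg/\Gamma'(\rad x)+O(\sqrt U)$. The error is $O(|W'(\rad x)|/\rho)$ by \eqref{eq:energy} and $U^{1/4}\geq c\rho$. This gives \eqref{eq:grad} with the factor $1-C/\rho$. It remains to obtain the factor $c$ when $\rho$ is bounded. If $|x|$ is bounded, use that $\Phi'\asymp n$ there and that the gradient of $g$ does not vanish. If $z(x)$ is bounded, a step towards the origin in the largest coordinate decreases $\rad x$ by at least $c$, and \eqref{eq:W} applies.
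\end{proof}

The correction to $U$ is
\[
\psi=U^\alpha,\qquad\alpha=\frac34-\frac1\lambda.
\]
Note that $\psi\asymp U^{3/4}$ where $z\geq3$. It is a strict supersolution of the linearized equation.

\begin{lemma}\label{lem:psi}
We have $L\psi\leq C(1+U^{1/4})$ on $\Z^d$. Where $z\geq\lambda^2$,
\[
\Big(\frac\kappa{2\sqrt U}-L\Big)\psi\geq c\lambda^{-3}U^{3/4}\rho^{-2}.
\]
\end{lemma}
\begin{proof}
Where $z<3$, the function $L\psi$ is bounded. Elsewhere, Taylor's formula gives
\[
L\psi=\alpha U^{\alpha-1}LU-\alpha(1-\alpha)\frac1{4d}\sum_eU_e^{\alpha-2}(\nabla_eU)^2,
\]
with $U_e$ between $U(x)$ and $U(x+e)$. Thus $U_e\asymp U$ and $U_e=U(1+O(1/\rho))$. Dropping the sum and using Lemma~\ref{lem:U} proves the first claim.

Let $Y=W'(\rad x)^2/(2d\kappa U^{3/2})$, so that $Y\geq4/3$ by \eqref{eq:energy}. By Lemma~\ref{lem:U},
\[
\Big(\frac\kappa{2\sqrt U}-L\Big)\psi\geq\kappa U^{\alpha-1/2}\Big[\frac12-\alpha-\frac C\rho+\alpha(1-\alpha)\max\Big(c,1-\frac C\rho\Big)Y\Big].
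\]
Here $\frac12-\alpha\geq-\frac14\geq-\frac3{16}Y$ and $\alpha(1-\alpha)\geq\frac3{16}+\frac1{4\lambda}$. If $\rho\geq\lambda^2$, the bracket is therefore at least $Y/(8\lambda)$. Otherwise $d\geq2$ and $|x|\leq\lambda^2$. Then $Y\geq c\lambda^{-6}R^2$ by \eqref{eq:logder}, and the bracket is at least $cY$. In both cases the right-hand side is at least $c\lambda^{-1}U^\alpha(W'(\rad x)/U)^2$, and \eqref{eq:logder} finishes the proof.
\end{proof}

\section{Localization and averaging}\label{sec:noise}

We first confine the process to a ball slightly larger than $\B_R$. We then show that the random part of \eqref{eq:main} averages out, even though it depends on $u$.

\subsection{Extinction}

Let $D=\B_{\lambda^5R}$. Let $u^D$ be the odometer obtained by firing only sites of $D$, one at a time according to a fixed rule, and let $T=\sum_xu^D(x)$. Label the oil particles, and after the last firing let each of them keep walking until it leaves $D$. Their trajectories are then $n$ independent simple random walks stopped on leaving $D$. In particular, $\E T^4\leq n^C$.

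The next lemma turns an upper bound on the odometer into a bound on its support. Like the fixation proof in \cite{CST21}, it uses that the excess of oil over water at a site evolves as a random walk.

\begin{lemma}\label{lem:ext}
Let $r\geq0$ and $1\leq\theta\leq n^2$ be deterministic. If w.o.p. $u^D\leq\theta$ outside $\B_r$, then w.o.p. $u^D=0$ outside $\B_{r+\lambda^3\theta^{1/4}}$.
\end{lemma}
\begin{proof}
Let $h=\E u^D$ and $|x|>r+1$. As the firings proceed, with $v$ the current odometer, the processes $a_x(v)$, $\hat a_x(v)$ and $Z_x(v)^2-(2-1/d)Pv(x)$ are martingales. The final number of pairs at $x$ is nonnegative. Hence \eqref{eq:pairs} and optional stopping give
\[
Lh(x)\geq\tfrac12\E|Z_x(u^D)|,\qquad\E Z_x(u^D)^2\geq Ph(x).
\]
We always have $|Z_x(u^D)|\leq T$, and by \eqref{eq:mod} we have $|Z_x(u^D)|\leq C\lambda\sqrt\theta$ w.o.p. Therefore
\[
\E Z_x(u^D)^2\leq C\lambda\sqrt\theta\,\E|Z_x(u^D)|+\epsilon,\qquad\epsilon=e^{-c\lambda^2}.
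\]
Since $Ph(x)\geq h(x)$, we obtain $Lh\geq\nu(h-\epsilon)$ outside $\B_{r+1}$, where $\nu=c/(\lambda\sqrt\theta)\leq1$.

Let $\tau$ be the hitting time of $\B_{r+1}$. Then $(1+\nu)^{-j}(h(X_j)-\epsilon)$ is a bounded submartingale up to time $\tau$, so
\[
h(x)\leq\epsilon+n^C\,\E_x(1+\nu)^{-\tau}.
\]
Because $\cosh\sqrt\nu\leq1+\nu$, the process $(1+\nu)^{-j}\exp(-\sqrt\nu\,X_j\cdot x/|x|)$ is a supermartingale. It follows that $\E_x(1+\nu)^{-\tau}\leq\exp(-\sqrt\nu(|x|-r-1))$. For $|x|>r+\lambda^3\theta^{1/4}$ we get $\Prob(u^D(x)>0)\leq h(x)\leq e^{-c\lambda^2}$. A union bound over $D$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:apriori}
W.o.p. the process stops, $u=u^D$, and $u\leq C\lambda^5(U+R^4)\leq n^2$. Moreover, the process stops almost surely, and $\E(\max u)^4\leq Cn^8$.
\end{lemma}
\begin{proof}
Let $G_D$ be the Green function of the walk killed on leaving $D$. Fix $x\in D$ and put $\gamma=G_D(x,x)\leq C\lambda^5R$. The number $\mathcal N$ of visits to $x$ by one oil trajectory satisfies $\E\mathcal N^k\leq k!\,G_D(o,x)\gamma^{k-1}$. Hence $\E e^{\mathcal N/(2\gamma)}\leq1+G_D(o,x)/\gamma$. By Chernoff's bound, w.o.p.
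\[
u^D(x)\leq2nG_D(o,x)+2\gamma\lambda^2.
\]
By \eqref{eq:W} and $n\asymp R^{d+2}$,
\[
nG_D(o,x)\leq n\big(g(x)-\Gamma(2\lambda^5R)\big)\leq CU(x)+C\lambda^5R^4.
\]
This proves the stated bound for $u^D$. Apply Lemma~\ref{lem:ext} with $r=R+1$ and $\theta=C\lambda^5R^4$. It shows that w.o.p. no site outside $\B_{C\lambda^{17/4}R}$ fires. Then no particle leaves $D$, and $u=u^D$. The last two claims follow from $u_n\leq u_N$, by applying the first claim to every $N\geq n$.
\end{proof}

\subsection{Averaging along the odometer}

For a cube $Q$ with $2^J$ sites per side, let $\mathcal D_j$ denote its partition into cubes with $2^j$ sites per side.

\begin{lemma}\label{lem:chain}
Let $Q\subseteq\B_{n/2}$ be such a cube, and let $q:Q\to\mathbb R$ be deterministic. W.o.p. the following holds for all $H\geq1$ and all $v:Q^+\to\{0,\dots,n^2\}$ simultaneously. If $|v-V|\leq4^JH$ on $Q^+$, and the second differences of $v-V$ inside $Q^+$ are at most $H$ in modulus, then
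\[
\Big|\sum_{y\in Q}q(y)\big(\tilde F_y(v)-\tilde F_y(V)\big)\Big|\leq C\lambda\sqrt H\sum_{j=0}^J2^j\sum_{Q'\in\mathcal D_j}\|q\|_{2,Q'}.
\]
\end{lemma}
\begin{proof}
For $Q'\in\mathcal D_j$ with lowest corner $y'$, let $p_{Q'}$ be the affine function that agrees with $v-V$ at $y',y'+e_1,\dots,y'+e_d$. Set $v_{Q'}=(V+p_{Q'})_+$. The hypothesis on second differences gives $|v-v_{Q'}|\leq C4^jH$ on $(Q')^+$.

Let $v_{Q'}^*$ be the function attached in this way to the dyadic parent of $Q'$, with $v_Q^*=V$. Then $|v_{Q'}-v_{Q'}^*|\leq C4^jH$ on $(Q')^+$. The affine functions have integer coefficients of size at most $n^C$. As $v$ varies, there are thus at most $n^C$ possible triples $(Q',v_{Q'},v_{Q'}^*)$, and w.o.p. \eqref{eq:subg} holds for all of them. On this event,
\[
\Big|\sum_{y\in Q'}q(y)\big(\tilde F_y(v_{Q'})-\tilde F_y(v^*_{Q'})\big)\Big|\leq C\lambda\sqrt H\,2^j\|q\|_{2,Q'}.
\]
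Summed over all dyadic cubes, the expressions inside the modulus telescope to $\sum_yq(y)(\tilde F_y(v_{\{y\}})-\tilde F_y(V))$. Finally, \eqref{eq:mod} gives $|\tilde F_y(v)-\tilde F_y(v_{\{y\}})|\leq C\lambda\sqrt H$. This error is covered by the term $j=0$.
\end{proof}

We now fix the parameters
\[
\Lambda=\lambda^{10}R^{1-\beta},\qquad z_0=\lambda^4\Lambda,\qquad\theta_0=\lambda^7z_0^4,\qquad\bar U=U+z_0^4.
\]
Let $\rho_0(x)=\min(1+|x|,z(x)+z_0)$ if $d\geq2$, and $\rho_0(x)=z(x)+z_0$ if $d=1$. Let $\ell=\ell(x)$ be the largest power of two not exceeding $\max(1,\rho_0(x)/(8d))$, and put
\[
Q_x=x+\{-\ell,\dots,\ell-1\}^d,\qquad Q_x^*=x+\{-4\ell,\dots,4\ell\}^d.
\]
Since $\rho_0$ is $1$-Lipschitz, \eqref{eq:W} gives
\begin{equation}\label{eq:scale}
\rho_0\asymp\ell\quad\text{and}\quad\bar U\asymp\bar U(x)\quad\text{on }Q_x^*,\qquad\ell^4\leq C\bar U(x),\qquad\ell\leq CR.
\end{equation}
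We can therefore fix a constant $C_1$ such that $\mu=C_1\ell^{-2}$ satisfies $\mu\geq\kappa/\sqrt{\bar U}$ on $Q_x$.

Define the defect
\begin{equation}\label{eq:xi}
\xi=L(u-U)-\kappa\big(\sqrt u-\sqrt U\big).
\end{equation}
By \eqref{eq:main},
\begin{equation}\label{eq:split}
\xi=\tilde F(u)+\big[\bar F(u)-\kappa\sqrt u\big]-\big[LU+n\delta_o-\kappa\sqrt U\big].
\end{equation}
The next proposition is the form of the comparison principle that we use.

\begin{proposition}\label{prop:touch}
W.o.p. the following holds for all $x\in D$ and all $M\geq\bar U(x)$ such that $u\leq M$ on $Q_x^*$. Suppose that $h\geq0$ on $\Z^d$, that $h(x)=0$, and that for some function $m$ and one choice of sign,
\[
(\mu-L)h\geq m\pm\xi\quad\text{on }Q_x.
\]
Then $\min_{Q_x}m\leq C\lambda^3\sqrt M\,\ell^{-\beta}$.
\end{proposition}
\begin{proof}
Let $\tau$ be the exit time from $Q_x$, and define the deterministic kernel
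\[
K(y)=\sum_{j\geq0}(1+\mu)^{-j-1}\Prob_x(X_j=y,\ j<\tau).
\]
Since $h\geq0$, we have $0=h(x)\geq\sum_yK(y)(\mu-L)h(y)$. Also $\sum_yK(y)\geq c\ell^2$, because $\Prob_x(\tau>j)\geq1/2$ for $j\leq c\ell^2$. It thus suffices to prove
\begin{equation}\label{eq:avg}
\Big|\sum_yK(y)\xi(y)\Big|\leq C\lambda^3\sqrt M\,\ell^{2-\beta}.
\end{equation}
The kernel $K$ is at most the Green function of $Q_x$. Hence \eqref{eq:green} gives
\[
K(y)\leq C\ell(1+|y-x|)^{1-d},\qquad\sum_yK(y)\leq C\ell^2,\qquad\|K\|_{2,Q_x}\leq C\lambda^{1/2}\ell^{2-\beta}.
\]
We bound the terms of \eqref{eq:split} in turn, using repeatedly that $M^{1/4}\leq C\sqrt M/\ell$ by \eqref{eq:scale}.

\emph{The two brackets.} By Lemma~\ref{lem:U}, the second bracket is $O(\sqrt M/\ell)$ on $Q_x$. Indeed, $\rho\asymp\ell$ where $z\geq z_0$, and the bracket is $O(z_0)=O(M^{1/4})$ elsewhere. By \eqref{eq:mean}, the first bracket is at most $C+\kappa|Lu|^{1/2}$ in modulus, and $|Lu|\leq C\lambda\sqrt M+n\delta_o$ by \eqref{eq:main} and \eqref{eq:mod}. If $o\in Q_x$, then either $d\geq2$, $\ell\asymp1$ and $M\geq cn$, or $d=1$, $\ell\asymp R$ and $M\geq cR^4$. In both cases $\sqrt n\leq C\sqrt M\ell^{-\beta}$. Thus both brackets are $O(\lambda\sqrt M\ell^{-\beta})$ on $Q_x$.

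\emph{The term $\tilde F(V)$.} Apply \eqref{eq:subg} with $v=V$ and $v'=0$. It gives, w.o.p.,
\[
\Big|\sum_yK(y)\tilde F_y(V)\Big|\leq C\lambda^{3/2}\sqrt M\ell^{2-\beta}.
\]

\emph{The term $\tilde F(u)-\tilde F(V)$.} By \eqref{eq:main}, \eqref{eq:mod} and Lemma~\ref{lem:U}, we have $|L(u-V)|\leq C\lambda\sqrt M$ on $x+[-3\ell,3\ell]^d$. By \eqref{eq:second}, the function $u$ satisfies the hypotheses of Lemma~\ref{lem:chain} on $Q_x$, with $2^J=2\ell$ and $H=C\lambda^2M\ell^{-2}$.

The boundedly many cubes of $\mathcal D_j$ within distance $2^j$ of $x$ contribute at most $C\|K\|_{2,Q_x}$ to $\sum_{Q'\in\mathcal D_j}\|K\|_{2,Q'}$. On each remaining cube, our upper bound for $K$ is constant up to a bounded factor. These cubes therefore contribute at most $C2^{-jd/2}\ell^2$ in total. Consequently,
\[
\sum_{j=0}^J2^j\sum_{Q'\in\mathcal D_j}\|K\|_{2,Q'}\leq C\ell\|K\|_{2,Q_x}+C\ell^2\sum_{j=0}^J2^{j(1-d/2)}\leq C\lambda\ell^{3-\beta}.
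\]
Multiplying by $C\lambda\sqrt H$ gives $C\lambda^3\sqrt M\ell^{2-\beta}$. This proves \eqref{eq:avg}. The events used do not depend on $M$, and we intersect them over $x\in D$.
\end{proof}

\section{Fluctuations of the limit shape}\label{sec:shape}

We now trap $u$ between $U-\Lambda\psi-\theta_0$ and $U+\Lambda\psi+\theta_0$, in every dimension $d\geq1$. We work on the events of Lemma~\ref{lem:apriori} and Proposition~\ref{prop:touch}.

Two observations serve for both bounds. First, $\Lambda\psi\leq\Lambda\bar U^{3/4}\leq\lambda^{-4}\bar U$. Second, suppose that $U(x)\geq\lambda z_0^4$. By \eqref{eq:scale}, on $Q_x$ we have $U\asymp U(x)$, $z\geq z_0$, and $\rho\asymp\ell\leq CU^{1/4}$. By Lemma~\ref{lem:psi}, on $Q_x$,
\begin{equation}\label{eq:margin}
\Lambda\Big(\frac\kappa{2\sqrt U}-L\Big)\psi\geq c\Lambda\lambda^{-3}U^{3/4}\ell^{-2}\geq c\max\Big(\lambda\Lambda^2,\ \lambda^7\sqrt{U(x)}\,\ell^{-\beta}\Big).
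\end{equation}
For the first entry of the maximum we used $U^{3/4}\ell^{-2}\geq cU^{1/4}\geq cz_0$. For the second we used $U^{3/4}\ell^{-2}\geq c\sqrt U/\ell$ and $\ell\leq CR$.

\subsection{Outer bound}

\begin{lemma}\label{lem:upper}
W.o.p. $u\leq U+\Lambda\psi+\theta_0$ on $\Z^d$.
\end{lemma}
\begin{proof}
Suppose that $\theta=\max(u-U-\Lambda\psi)>\theta_0$. The maximum is attained at some $x\in D$. Let $f=U+\Lambda\psi+\theta$ and $h=f-u$, so that $h\geq0$ and $h(x)=0$. On $Q_x^*$ we have $u\leq f\leq M:=C(U(x)+\theta)$.

Since $f\geq\bar U$, on $Q_x$ we have $\mu h\geq\kappa h/\sqrt f\geq\kappa(\sqrt f-\sqrt u)$. Together with \eqref{eq:xi}, this gives
\[
(\mu-L)h\geq m+\xi,\qquad m=\kappa\big(\sqrt f-\sqrt U\big)-\Lambda L\psi.
\]
We show that $m\geq c\lambda^4\sqrt M\ell^{-\beta}$ on $Q_x$, which contradicts Proposition~\ref{prop:touch}.

\emph{Case 1: $\theta<\lambda^6U(x)$.} Then $U(x)\geq\lambda z_0^4$ and $M\leq C\lambda^6U(x)$. The inequality $\sqrt{1+t}\geq1+t/2-t^2/8$ and \eqref{eq:margin} yield
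\[
m\geq\Lambda\Big(\frac\kappa{2\sqrt U}-L\Big)\psi-C\Lambda^2\geq c\lambda^7\sqrt{U(x)}\,\ell^{-\beta}\geq c\lambda^4\sqrt M\ell^{-\beta}.
\]

\emph{Case 2: $\theta\geq\lambda^6U(x)$.} Then $M\asymp\theta$, and $U\leq C\lambda^{-6}\theta$ on $Q_x$. By Lemma~\ref{lem:psi},
\[
m\geq c\sqrt\theta-C\Lambda\theta^{1/4}\geq c\sqrt M.
\]
Lemma~\ref{lem:apriori} gives $\lambda^6U(x)\leq u(x)\leq C\lambda^5(U(x)+R^4)$, so $U(x)\leq CR^4/\lambda$. This forces $|x|\geq R/2$, and hence $\ell\geq cz_0$. Thus $\ell^\beta\geq c\lambda^7$, and the claim follows.
\end{proof}

\subsection{Inner bound}

\begin{lemma}\label{lem:lower}
W.o.p. $u\geq U-\Lambda\psi-\theta_0$ on $\Z^d$.
\end{lemma}
\begin{proof}
Let $f=U-\Lambda\psi$, and suppose that $\theta=\max(f-u)>\theta_0$ is attained at $x$. Then $U(x)>\theta_0$, so $x\in D$ and \eqref{eq:margin} applies. By Lemma~\ref{lem:upper}, we have $u\leq M:=CU(x)$ on $Q_x^*$.

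Put $h=u-f+\theta$, so that $h\geq0$ and $h(x)=0$. On $Q_x$ we have $f\geq\bar U/4$ and $u\leq f+h$. Therefore $\mu h\geq\kappa h/(2\sqrt f)\geq\kappa(\sqrt u-\sqrt f)$. By \eqref{eq:xi}, concavity of the square root, and \eqref{eq:margin},
\[
(\mu-L)h\geq\kappa\big(\sqrt U-\sqrt f\big)-\Lambda L\psi-\xi\geq\Lambda\Big(\frac\kappa{2\sqrt U}-L\Big)\psi-\xi\geq c\lambda^7\sqrt M\ell^{-\beta}-\xi.
\]
This contradicts Proposition~\ref{prop:touch}.
\end{proof}

\begin{proposition}\label{prop:shape}
Let $d\geq1$ and $\Theta=\lambda^{16}R^{1-\beta}$. W.o.p.
\[
\max_{\Z^d}\big|u^{1/4}-U^{1/4}\big|\leq\Theta\qquad\text{and}\qquad\B_{R-\lambda^4\Theta}\subseteq\mathcal S_n\subseteq\B_{R+\lambda^4\Theta}.
\]
\end{proposition}
\begin{proof}
By the last two lemmas, $|u-U|\leq\Lambda\psi+\theta_0$. Where $U\geq\theta_0$, this gives
\[
|u^{1/4}-U^{1/4}|\leq|u-U|\,U^{-3/4}\leq\Lambda+\theta_0^{1/4}.
\]
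Elsewhere both $u$ and $U$ are at most $3\theta_0$. Since $\theta_0^{1/4}=\lambda^{-1/4}\Theta$, the first claim follows. It implies the inner inclusion, because $U^{1/4}\geq cz$ where $z\geq3$. It also gives $u\leq\Theta^4$ outside $\B_{R+1}$, so the outer inclusion follows from Lemma~\ref{lem:ext}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $d\geq2$ we have $\Theta=\lambda^{16}$, so (a) is contained in Proposition~\ref{prop:shape}. Part (b) follows as well, because $|\rad x-|x||\leq C$ and $W^{1/4}$ is Lipschitz on $[\varepsilon R/2,\infty)$ with a constant independent of $n$.
\end{proof}

\section{Gaussian fluctuations on the line}\label{sec:line}

In this section $d=1$ and $c_1=1/(72\pi)$. Thus $U=c_1z^4$, $\kappa/(2\sqrt U)=3/z^2$, and $\Theta=\lambda^{16}R^{1/2}$. Write $v=u-U$. By Proposition~\ref{prop:shape}, w.o.p.
\begin{equation}\label{eq:rough}
|v|\leq C\Theta(z+\Theta)^3,\qquad\big|\sqrt u-\sqrt U\big|\leq C\Theta(z+\Theta).
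\end{equation}

\subsection{The odometer}

We show that $v$ is close to a weighted sum of the variables
\[
S_y=\tfrac12\big(|Z_y(V)|-\E|Z_y(V)|\big),
\]
which no longer involve $u$. For real $y$, let $k_x(y)=R\,G(x/R,y/R)$ if $|y|<R$, and $k_x(y)=0$ otherwise.

\begin{lemma}\label{lem:linear}
W.o.p., for all $x\in\Z$ with $z(x)\geq R^{31/32}$,
\[
v(x)=-\sum_yk_x(y)S_y+O\big(\lambda^CR^{27/8}\big).
\]
\end{lemma}
\begin{proof}
Write $k=k_x$. The function $\chi$ is $C^1$ and solves $\chi''=6\chi/(1-|t|)^2$. The Wronskian $\chi'(t)\chi(-t)+\chi(t)\chi'(-t)$ is constant and equals $-6$. Hence $k''=6k/z^2$ on $(-R,R)\setminus\{x\}$, and $k'$ jumps by $-2$ at $x$. The formula for $\chi$ gives
\[
0\leq k(y)\leq C\min\big(z(y),\,z(y)^3/z(x)^2\big),\qquad|k'|\leq Ck/z.
\]
So $k/z^2$, extended by zero, is Lipschitz with constant $Cz(x)^{-2}$. It follows that $Lk=3k/z^2-\delta_x+O(z(x)^{-2})$, where the error vanishes outside $\B_{R+1}$. Summing by parts and using \eqref{eq:xi}, we obtain
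\[
v(x)=\sum_{|y|<R}k(y)\Big[\frac{\kappa(\sqrt u-\sqrt U)^2}{2\sqrt U}-\xi\Big](y)+O\big(z(x)^{-2}R\max|v|\big).
\]
By \eqref{eq:rough}, the last term and the contribution of the square are at most $C\Theta^2R^4z(x)^{-2}\leq\lambda^CR^{49/16}$. As in the proof of Proposition~\ref{prop:touch}, the two brackets in \eqref{eq:split} are $O(\lambda R)+O(R^{3/2})\delta_o$. They contribute $O(\lambda R^3)$.

Next we replace $\tilde F(u)$ by $\tilde F(V)$. Partition an interval containing $[-R,R]$ into $O(R^{1/4})$ intervals with $2^J\asymp R^{3/4}$ sites each. We have $|u-V|\leq C\lambda^{16}R^{7/2}$, and the second differences of $u-V$ have modulus $2|L(u-V)|\leq C\lambda R^2$. Thus Lemma~\ref{lem:chain} applies on each interval with $H=\lambda^{17}R^2$. Since $k\leq CR$, the total error is at most
\[
CR^{1/4}\lambda\sqrt H\sum_{j=0}^J2^j\cdot2^{J-j}\cdot R\,2^{j/2}\leq\lambda^CR^{27/8}.
\]

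Finally, $\tilde F_y(V)=S_y-\frac12(a_y(V)+\hat a_y(V))$. Put $A_y=A_{y,+1}(V(y))$. Since $A_{y,-1}=-A_{y,+1}$, we have $a_y(V)=A_{y-1}-A_{y+1}$, and
\[
\sum_yk(y)a_y(V)=\sum_y\big(k(y+1)-k(y-1)\big)A_y.
\]
As $|k'|\leq C$, this is w.o.p. $O(\lambda R^{5/2})$ by Hoeffding's inequality. The same holds for $\hat a$.
\end{proof}

\begin{lemma}\label{lem:clt}
Let $q_n:\Z\to\mathbb R$ be deterministic and supported on $(-R,R)$, with $|q_n|\leq CR^2(1+z)^{-2}$. Suppose that $q_n(\lfloor tR\rfloor)\to q(t)$ locally uniformly on $(-1,1)$, with $q$ continuous. Then $R^{-5/2}\sum_yq_n(y)S_y$ converges in law, with convergence of the variance, to a centered normal variable of variance
\[
\sigma^2c_1\int_{-1}^1q(t)^2(1-|t|)^4\,dt.
\]
\end{lemma}
\begin{proof}
We have $Z_y(V)=\zeta_{y-1}-\zeta_{y+1}$, where the $\zeta_y=A_y-\hat A_y$ are independent, and $\zeta_y$ is a sum of $V(y)$ bounded i.i.d. centered terms of variance $1/2$. Thus $(S_y)$ is $2$-dependent, $S_y$ is independent of $S_{y+1}$, and the variables $R^{-2}q_n(y)S_y$ have uniformly bounded fourth moments.

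If $y/R\to t\in(-1,1)$, then $(Z_y(V),Z_{y+2}(V))/\sqrt{U(y)}$ converges, with all moments, to a pair $(\mathsf N,\mathsf N')$ of standard normal variables with correlation $-1/2$. For this pair, $\E|\mathsf N\mathsf N'|=\frac2\pi(\frac{\sqrt3}2+\frac\pi{12})$. Therefore
\[
\frac{\operatorname{Var}S_y+2\operatorname{Cov}(S_y,S_{y+2})}{U(y)}\to\frac14\Big[1-\frac2\pi+\frac4\pi\Big(\frac{\sqrt3}2+\frac\pi{12}-1\Big)\Big]=\sigma^2.
\]
Dominated convergence gives the limit of the variance. If this limit is zero, we are done. Otherwise we apply the central limit theorem for $2$-dependent triangular arrays with bounded fourth moments and linearly growing variance \cite{B73}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}(a)]
For $x=\lfloor sR\rfloor$ we have $U(x)=c_1R^4(1-|s|)^4+O(R^3)$. The weights $k_x/R$ satisfy the hypotheses of Lemma~\ref{lem:clt} with $q=G(s,\cdot)$. Since $27/8<7/2$, Lemma~\ref{lem:linear} and the Cram\'er--Wold device give the convergence in law.

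By the fourth moment bound in Lemma~\ref{lem:apriori}, the error in Lemma~\ref{lem:linear} is also $o(R^{7/2})$ in $L^2$. Hence the variances converge. For $s=0$ we have $G(0,t)=\frac13(1-|t|)^3$, so $\operatorname{Var}\mathcal Z(0)=\frac2{99}\sigma^2c_1=\sigma^2/(3564\pi)$.
\end{proof}

\subsection{The extreme particles}

Let $x_0=\lfloor R-R^{31/32}\rfloor$ and $z_*=R-x_0$. We show that the single value $u(x_0)$ determines $r_n^+$ up to $o(R^{1/2})$. To do so, we compare $u$ with smaller copies of the process.

\begin{lemma}\label{lem:edge}
Let $R_*=(u(x_0)/c_1)^{1/4}$ and $\Theta'=\lambda^{21}z_*^{1/2}$. W.o.p. $|r_n^+-x_0-R_*|\leq5\Theta'$.
\end{lemma}
\begin{proof}
We first record a monotonicity property. Let $w$ and $w'$ be the odometers, built from the same stacks, of two point sources located in $(-\infty,x_0]$. We claim that
\begin{equation}\label{eq:mono}
w(x_0)\leq w'(x_0)\quad\Longrightarrow\quad w\leq w'\text{ on }[x_0,\infty).
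\end{equation}
Indeed, let $\tilde w$ equal $w$ on $(-\infty,x_0]$ and $\min(w,w')$ on $(x_0,\infty)$. Then $\tilde w\leq w$ everywhere, and $\tilde w\leq w'$ on $[x_0,\infty)$. Compare $\tilde w$ with $w$ at the sites where they agree, and with $w'$ at the other sites, which carry no source. The monotonicity of \eqref{eq:pairs} shows that $\tilde w$ leaves no pairs when we start from the source of $w$. The least action principle gives $w\leq\tilde w$, which proves \eqref{eq:mono}.

Now consider all $n'$ for which $R'=(18\pi n')^{1/3}$ lies in $[z_*/2,2z_*]$. Let $u'$ be the odometer of $n'$ pairs started at $x_0$. By Proposition~\ref{prop:shape} and a union bound, w.o.p. all these odometers satisfy
\[
\big|(u'(y)/c_1)^{1/4}-(R'-|y-x_0|)_+\big|\leq\Theta'\quad\text{for all }y,\qquad u'(y)=0\quad\text{for }y>x_0+R'+\Theta'.
\]
We have $R_*=z_*+O(\Theta)$, and consecutive values of $R'$ differ by less than $1$. So we can choose one radius in $[R_*-\Theta'-1,R_*-\Theta']$ and one in $[R_*+\Theta',R_*+\Theta'+1]$. The corresponding odometers bound $u$ from below and from above at $x_0$. By \eqref{eq:mono}, they do so on all of $[x_0,\infty)$. With $Y=x_0+R_*$, we obtain
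\[
(u(y)/c_1)^{1/4}\geq Y-y-3\Theta'\quad\text{for }y\geq x_0,\qquad u(y)=0\quad\text{for }y\geq Y+3\Theta'.
\]
In particular, $r_n^+\leq Y+5\Theta'$.

Suppose that $r_n^+\leq y_1:=\lfloor Y-4\Theta'\rfloor$. For each $y\geq y_1$, oil then crosses the edge $\{y,y+1\}$ equally often in both directions, so
\[
\tfrac12u(y)+A_{y,+1}(u(y))=\tfrac12u(y+1)+A_{y+1,-1}(u(y+1)).
\]
By \eqref{eq:mod}, this implies $\sqrt{u(y)}-\sqrt{u(y+1)}\leq2\lambda$. Summing over at most $8\Theta'$ edges gives $\sqrt{u(y_1)}\leq16\lambda\Theta'$. This contradicts $\sqrt{u(y_1)}\geq\sqrt{c_1}\,(\Theta')^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}(b)]
By \eqref{eq:rough}, w.o.p.
\[
R_*=z_*+\frac{v(x_0)}{4c_1z_*^3}+O(\Theta^2/z_*).
\]
Each of $\Theta'$, $\Theta^2/z_*$ and $\lambda^CR^{27/8}z_*^{-3}$ is $o(R^{1/2})$. Lemmas~\ref{lem:linear} and~\ref{lem:edge} therefore give, w.o.p.,
\[
\frac{r_n^+-R}{R^{1/2}}=-R^{-5/2}\sum_yq_n(y)S_y+o(1),\qquad q_n=\frac{R^2k_{x_0}}{4c_1z_*^3}.
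\]
For $-R<y\leq x_0$ we have $q_n(y)=\chi(-y/R)/(12c_1)$, and for $y>x_0$ we have $q_n(y)\leq CR^2z_*^{-2}$. Thus Lemma~\ref{lem:clt} applies with $q(t)=\chi(-t)/(12c_1)$. By reflection, the same representation holds for $r_n^-$, with $q(t)=\chi(t)/(12c_1)$. The Cram\'er--Wold device gives a joint Gaussian limit. Finally,
\[
\int_{-1}^1\chi(t)^2(1-|t|)^4\,dt=\frac1{11}+\frac1{25}\int_0^1(6-t^5)^2\,dt=\frac{16}{11},
\]
\[
\int_{-1}^1\chi(t)\chi(-t)(1-|t|)^4\,dt=\frac25\int_0^1(6t^5-t^{10})\,dt=\frac4{11}.
\]
The correlation is therefore $1/4$, and the variance is
\[
\frac{\sigma^2}{144c_1}\cdot\frac{16}{11}=\frac{8\pi}{11}\sigma^2=\frac{8\pi+12\sqrt3-36}{33}.\qedhere
\]
\end{proof}

\section{Concluding remarks and open questions}

Theorem~\ref{thm:main2} gives the exact order of the fluctuations on the line. In higher dimensions, two natural problems remain.

\textbf{The power of the logarithm.} We did not optimize the exponent $20$ in Theorem~\ref{thm:main}, and we prove no lower bound for $d\geq2$. For IDLA, the upper bounds are of order $\log n$ in the plane and $\sqrt{\log n}$ in higher dimensions \cite{AG13,JLS12,JLS13}.

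\begin{question}
For $d\geq2$, what is the order of the difference between the outer and inner radii of $\mathcal S_n$?
\end{question}

\textbf{Gaussian limits in higher dimensions.} A formal linearization suggests that $u-U$ has order $R^{4-d/2}$ in the bulk when $d\leq3$. For $d=2$, this matches the bound of Theorem~\ref{thm:main}(b) up to logarithms. However, the error in Lemma~\ref{lem:chain} is then no smaller than the expected main term, so the argument of Section~\ref{sec:line} does not apply.

\begin{question}
For $d\in\{2,3\}$, does $R^{d/2-4}(u-U)(\lfloor R\,\cdot\rfloor)$ converge to a Gaussian field $\mathcal Z$ on the unit ball, for which $\big(\frac\kappa{2\sqrt\varphi}-\frac1{2d}\Delta\big)\mathcal Z$ is a constant multiple of $\sqrt\varphi$ times white noise?
\end{question}

\end{document}
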